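# Tamm's theorem, complexification, and the van den Dries–Miller conjecture for $\mathbb R_{\mathrm{an,exp}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results about $\mathbb R_{\mathrm{an,exp}}$. First, the analytic locus, the $C^\infty$ locus and the local Hölder exponent of every definable function are definable. Second, every definable real analytic function has a definable holomorphic extension, uniformly in parameters. Third, every proper reduct of $\mathbb R_{\mathrm{an,exp}}$ that expands $\mathbb R_{\mathrm{an}}$ is generated over $\mathbb R_{\mathrm{an}}$ by power functions. The last result proves a conjecture of van den Dries and Miller.

## 1. Introduction

*Definable* means definable with parameters in $\mathbb R_{\mathrm{an,exp}}$, unless another structure is named. *Subanalytic* means definable in $\mathbb R_{\mathrm{an}}$. We write $\mathbb N=\{0,1,2,\dots\}$ and put $\dim\emptyset=-\infty$.

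### Regularity

Tamm [T] proved that a subanalytic function is analytic wherever it is $C^N$, for some $N$ depending only on the function. Hence its analytic locus is subanalytic. Van den Dries and Miller [DM94] proved this with parameters and real power functions. Kaiser and Opris [KO] extended it to log-analytic functions. Opris [O1] extended it to restricted log-exp-analytic functions, in which only locally bounded functions may be exponentiated.

For general definable functions no such $N$ exists, as $|y|^x$ and $e^{-1/y^2}$ show. To our knowledge it has remained unknown whether the analytic and $C^\infty$ loci are nevertheless definable.

For non-integer $\gamma>0$, let $C^\gamma$ denote the usual Hölder class. The *local Hölder exponent* of $f$ at $p$ is
$$s_f(p)=\sup\big(\{0\}\cup\{\gamma\in(0,\infty)\setminus\mathbb N : f\text{ is }C^\gamma\text{ near }p\}\big)\in[0,\infty].$$

**Theorem A.** *Let $f$ be a definable function on an open subset of $\mathbb R^n$.*

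1. *The function $s_f$ is definable.*
2. *The set of points near which $f$ is $C^\infty$ is definable, and so is the set of points near which $f$ is analytic.*
3. *For definable $X\subset\mathbb R^n$, the set of points of $X$ near which $X$ is a $C^\infty$ submanifold is definable. The same holds for analytic submanifolds.*

The literal parametric version is false: for $a>0$, the function $y\mapsto|y|^a$ is analytic at $0$ exactly when $a$ is an even integer. We show that integrality conditions of this kind are the only obstruction. Write $f_a=f(a,\cdot)$.

**Theorem B.** *Let $f:A\times\mathbb R^n\to\mathbb R$ be definable, with $A\ne\emptyset$. There are a definable function $\sigma:A\times\mathbb R^n\to[0,\infty]$, a definable set $W\subset A\times\mathbb R^n$, and a definable set $\Lambda\subset A\times\mathbb R$ with finite fibres $\Lambda_a$, such that:*

1. *$\dim\{a: m\in\Lambda_a\}<\dim A$ for every $m\in\mathbb N$;*
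2. *if $\Lambda_a\cap\mathbb N=\emptyset$, then $s_{f_a}=\sigma(a,\cdot)$ and $W_a$ is the analytic locus of $f_a$.*

### Complexification

Kaiser [K] showed that analytic subanalytic functions have subanalytic holomorphic extensions. He also obtained definable extensions for definable analytic functions of one variable. Opris [O2] treated restricted log-exp-analytic functions and recorded the general case of $\mathbb R_{\mathrm{an,exp}}$ as unsolved. We settle it, with parameters.

**Theorem C.** *Let $U\subset A\times\mathbb R^n$ and $f:U\to\mathbb R$ be definable. Suppose that each $U_a$ is open and each $f_a$ is analytic on $U_a$.*

1. *There are a definable set $\Omega\subset A\times\mathbb C^n$ and a definable function $F:\Omega\to\mathbb C$ such that each $\Omega_a$ is an open neighbourhood of $U_a$ and $F_a$ is a holomorphic extension of $f_a$.*
2. *There are a subanalytic function $G$ and a definable map $c$ on $U$ such that, for every $(a,p)\in U$,*
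$$f_a(p+y)=G(c(a,p),y)\quad\text{for all }y\text{ near }0.$$

### Intermediate structures

We compare structures on $\mathbb R$ by inclusion of their definable sets. Given a structure $\mathcal R$ and a subfield $\mathbb F\subset\mathbb R$, let $\mathcal R^{\mathbb F}$ be its expansion by the functions $x^\lambda$ on $(0,\infty)$ for $\lambda\in\mathbb F$. Let $\mathcal R_{\exp}=(\mathcal R,\exp)$.

Van den Dries and Miller [DM96] conjectured that no structure lies strictly between $\mathbb R_{\mathrm{an}}^{\mathbb R}$ and $\mathbb R_{\mathrm{an,exp}}$. Soufflet [S] and Kuhlmann and Kuhlmann [KK] proved this at the level of functions of one real variable. Jones and Le Gal [JL] treated the structures between $\mathcal R$ and $\mathcal R^{\mathbb R}$, and discussed the conjecture over general $\mathcal R$. We prove it in that generality.

**Theorem D.** *Let $\mathcal R$ be a polynomially bounded o-minimal expansion of the real field that defines $\exp|_{[0,1]}$. If $\mathcal R\subset\mathcal S\subsetneq\mathcal R_{\exp}$, then $\mathcal S=\mathcal R^{\mathbb F}$, where $\mathbb F$ is the field of exponents of $\mathcal S$. In particular, the van den Dries–Miller conjecture holds.*

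The hypothesis $\mathcal R\subset\mathcal S$ matters. Randriambololona [R] constructed infinitely many maximal polynomially bounded reducts of $\mathbb R_{\mathrm{an,exp}}$.

### Method

All four theorems rest on Proposition 3.2. At a suitable cut, it writes a definable function as a function of the polynomially bounded structure plus a remainder whose size no such function can have. Theorem D follows by applying this at the first cut where definability in $\mathcal R^{\mathbb F}$ could fail. For Theorems A–C we use it to construct a single subanalytic family of holomorphic functions. The rate of approximation by this family measures the regularity of $f$ to all orders at once.

Section 3 adapts the construction of Hardy fields in [DMM]; see also [KK]. The iterated logarithms in Section 4 are the logarithmic scales of [LR]. The relation between symmetric cuts and immediate extensions is familiar from [KKS]. Separating the terms with exponents in $\mathbb N$ follows [DM94] and [KO].

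## 2. Tools

We use the basic theory of o-minimality [D98] freely. All real numbers are named by constants. In an elementary extension, *finite* and *infinitesimal* are meant relative to $\mathbb R$.

Let $\mathcal P$ be a polynomially bounded o-minimal expansion of the real field that defines $\exp|_{[0,1]}$. Let $\mathbb F$ be its field of exponents, that is, the set of $\lambda$ for which $x^\lambda$ is $\mathcal P$-definable on $(0,\infty)$. Let $L$ be an elementary extension of $\mathcal P_{\exp}$. For $X\subset L$, write $\langle X\rangle$ for the closure of $X$ under $\mathcal P$-definable functions. This closure has the exchange property.

**(T1)** ([DMM] for $\mathbb R_{\mathrm{an}}$; [DS00, Theorem B] in general.) The structure $\mathcal P_{\exp}$ is o-minimal. Its definable functions are piecewise compositions of $\mathcal P$-definable functions, $\exp$ and $\log$.

The next two statements are preparation theorems, evaluated at a point of $L$. In both, $E=\langle E\rangle$, $t\notin E$ and $g\in\langle E,t\rangle$.

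**(T2)** ([DS02].) We have $g=a|t-\theta|^\lambda u$ with $a,\theta\in E$, $\lambda\in\mathbb F$ and $1/2<u<2$.

**(T3)** ([LR]; see also [KO, Remark 2.10].) If $\mathcal P=\mathbb R_{\mathrm{an}}$, then
$$g=a|t-\theta|^q\,U\big(b_1|t-\theta|^{p_1},\dots,b_l|t-\theta|^{p_l}\big).$$
Here $a,\theta,b_i\in E$, the exponents are rational, the arguments of $U$ lie in $[-1,1]$, and $U$ is real analytic near $[-1,1]^l$.

**(T4)** ([DL]; see also [D05].) Let $\mathbb R^*$ be a proper elementary extension of $\mathbb R_{\mathrm{an,exp}}$, and let $(\mathbb R^*,\mathbb R)$ be its expansion by a predicate for $\mathbb R$. Every subset of $\mathbb R^N$ that is definable without parameters in this pair is definable in $\mathbb R_{\mathrm{an,exp}}$. This follows from quantifier elimination for tame pairs, since the standard part map is the identity on $\mathbb R$.

**(T5)** (Cf. [DD].) Let $H=\sum_jA_j(C)T^j\in\mathbb R\{C,T\}$ be a convergent power series, where $C$ is a tuple of variables. Then, for some $N$,
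$$H=\sum_{j\le N}A_j(C)\,T^j\,u_j(C,T),\qquad u_j\in1+T\,\mathbb R\{C,T\}.$$

To see this, choose $N$ such that $A_0,\dots,A_N$ generate the ideal generated by all the $A_j$. The series $\sum_{j>N}A_jT^{j-N-1}$ lies in the ideal they generate in $\mathbb R[[C,T]]$. By faithful flatness it equals $\sum_{j\le N}A_jR_j$ with convergent $R_j$. Take $u_j=1+T^{N+1-j}R_j$.

Convergent series can be evaluated at infinitesimal arguments in any elementary extension of $\mathbb R_{\mathrm{an}}$, and identities between them remain valid there.

## 3. A decomposition in exponential extensions

Keep $\mathcal P,\mathbb F,L$ as above. Let $\mathcal O$ be any convex subring of $L$, with maximal ideal $\mathfrak o$ and valuation $v$. Write $x\asymp y$ if $v(x)=v(y)$. The value group is a real vector space via $\lambda v(x)=v(|x|^\lambda)$. If $E=\langle E\rangle$, then $vE:=v(E^\times)$ is an $\mathbb F$-subspace.

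**Lemma 3.1.** *Let $E=\langle E\rangle$, let $t>0$ satisfy $v(t)\notin vE$, and put $E'=\langle E,t\rangle$.*

(a) *$vE'=vE\oplus\mathbb Fv(t)$.*

(b) *Every $g\in E'$ equals $\theta+\psi$, where $\theta\in E$ and either $\psi=0$ or $v(\psi)\notin vE$.*

(c) *$E'\cap\mathcal O\subset(E\cap\mathcal O)+\mathfrak o$.*

*Proof.* For $\theta\in E$ we have $v(t-\theta)=\min(v(t),v(\theta))$. Thus (T2) gives (a).

For (b), suppose $g\notin E$. By exchange, $t\in\langle E,g\rangle$. By (T2), $t\asymp a|g-\theta|^\lambda$ with $a,\theta\in E$ and $\lambda\in\mathbb F$. Hence $v(g-\theta)\notin vE$.

For (c), apply (b) to $g\in E'\cap\mathcal O$. If $\psi\ne0$, then $v(\theta)\ne v(\psi)$, so both summands lie in $\mathcal O$. Also $v(\psi)\neq0$, so $\psi\in\mathfrak o$. ∎

**Proposition 3.2.** *Let $K\preccurlyeq L$, and suppose that $L$ is the $\mathcal P_{\exp}$-definable closure of $K\cup\{t_0\}$. Suppose that $t_0,t_1,\dots$ are positive elements of $L$ such that*

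- *the values $v(t_j)$ are $\mathbb F$-linearly independent over $vK$;*
- *$\log t_j\in\langle K,t_0,t_1,\dots\rangle$ for all $j$.*

*Then every $g\in L$ equals $\varphi+\psi$, where $\varphi\in\langle K,t_0\rangle$ and either $\psi=0$ or $v(\psi)\notin vK+\mathbb Fv(t_0)$.*

*Proof.* By Zorn's lemma, extend $\{t_0,t_1,\dots\}$ to a maximal set $\mathfrak B$ of positive elements whose values are $\mathbb F$-linearly independent over $vK$ and whose logarithms lie in $E:=\langle K,\mathfrak B\rangle$. Repeated use of Lemma 3.1 gives
$$vE=vK\oplus\bigoplus_{b\in\mathfrak B}\mathbb Fv(b),\qquad E\cap\mathcal O=(K\cap\mathcal O)+(E\cap\mathfrak o).$$

Every positive element of $E$ is therefore a finite product $\beta(1+\eta)\prod b^{\lambda_b}$, with $\beta\in K^{>0}$, $\eta\in E\cap\mathfrak o$ and $\lambda_b\in\mathbb F$. Since $\mathcal P$ defines $\log$ near $1$, the field $E$ is closed under $\log$.

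Now let $x\in E$. By maximality of $\mathfrak B$ we have $v(e^x)\in vE$. So $e^x=yu$ with $y\in E^{>0}$ and $u\in\mathcal O^\times$. Then $\log u=x-\log y$ lies in $E$. It also lies in $\mathcal O$, because $|\log u|\le u+1/u$. Write $\log u=\beta+\eta$ with $\beta\in K$ and $\eta\in E\cap\mathfrak o$. Then $e^x=ye^\beta e^\eta\in E$. Thus $E$ is also closed under $\exp$, and $E=L$ by (T1).

Choose distinct $b_1,\dots,b_m\in\mathfrak B\setminus\{t_0\}$ with $g\in E_m$, where $E_j=\langle K,t_0,b_1,\dots,b_j\rangle$. Applying Lemma 3.1(b) down this tower gives
$$g=\varphi+\psi_1+\dots+\psi_m.$$
Here $\varphi\in E_0$, and each nonzero $\psi_j$ has value in $vE_j\setminus vE_{j-1}$. These values are distinct. So $\psi=\sum\psi_j$ is zero or has one of these values, and none of them lies in $vE_0=vK+\mathbb Fv(t_0)$. ∎

## 4. Proof of Theorem D

Let $y$ lie in an ordered extension of $K$, with $y\notin K$. Call its cut in $K$ *symmetric* if $K^{<y}$ is nonempty with no maximum, $K^{>y}$ is nonempty with no minimum, and the cofinality of the first set equals the coinitiality of the second.

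**Lemma 4.1.** *Let $K\preccurlyeq L$ be elementary extensions of $\mathcal P_{\exp}$, with $L$ generated over $K$ by an element $y\notin K$ whose cut is not symmetric. Let $\mathcal O$ be the ring of finite elements of $L$. Then there is a sequence as in Proposition 3.2 with $t_0=|y-\theta_0|$ for some $\theta_0\in K$.*

*Proof.* Let $w\in L\setminus K$. By the monotonicity theorem, a $K$-definable monotone bijection between intervals sends $y$ to $w$. So the cut of $w$ is not symmetric either.

We claim that $v(w-\theta)\notin vK$ for some $\theta\in K$. Otherwise, for every $\theta\in K$ we can write $w-\theta=\beta(r+\eta)$ with $\beta\in K^\times$, $r\in\mathbb R^\times$ and $\eta$ infinitesimal. The point $\theta+\frac32r\beta\in K$ is then strictly closer to $w$ than $\theta$ is, and lies on the other side of $w$. So the distances from $w$ to the two sides of its cut form mutually coinitial sets without least elements. This makes the cut symmetric, a contradiction.

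By the claim we can choose $\theta_j\in K$ recursively so that
$$t_0=|y-\theta_0|,\qquad t_{j+1}=|\log t_j-\theta_{j+1}|$$
all have values outside $vK$. The condition on logarithms holds by construction. It remains to prove independence.

Each $t_{j+1}$ is infinite, since otherwise $t_j\asymp e^{\theta_{j+1}}\in K$. Also $\log t_{j+1}=\theta_{j+2}\pm t_{j+2}$, and the two summands have different values. Hence $t_{j+2}/\log t_{j+1}$ is finite, and $t_{j+2}/t_{j+1}$ is infinitesimal.

Suppose that $\sum_{j=i}^m\lambda_jv(t_j)\in vK$ with $\lambda_j\in\mathbb F$ and $\lambda_i\ne0$. Taking logarithms shows that $\sum_{j=i}^m\pm\lambda_jt_{j+1}$ differs from an element of $K$ by a finite element. The first term is infinite and dominates the others. So $v(t_{i+1})\in vK$, a contradiction. ∎

*Proof of Theorem D.* The structure $\mathcal S$ is o-minimal and does not define $\exp$. By Miller's dichotomy [M] it is polynomially bounded. Put $\mathcal P=\mathcal R^{\mathbb F}\subset\mathcal S$. Both $\mathcal P$ and $\mathcal S$ satisfy the assumptions of Section 2 with field of exponents $\mathbb F$, and $\mathcal P_{\exp}=\mathcal S_{\exp}=\mathcal R_{\exp}$.

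Use a language, of cardinality $\kappa$, that contains the languages of all these structures. Let $K$ be a $\kappa^+$-saturated elementary extension.

**Step 1.** *Every function $g:[0,1]\to K$ that is $\mathcal S$-definable over $K$ is $\mathcal P$-definable over $K$.* Here the interval is taken in $K$.

For each $\mathcal P$-formula $\chi$, let $I_\chi$ be the set of $x\in[0,1]$ such that $\chi$, with suitable parameters from $K$, defines a function agreeing with $g$ on $[0,x]$. This is an initial segment of $[0,1]$, definable in $K$. Put $I=\bigcup_\chi I_\chi$. Then $0\in I$.

Suppose that $1\notin I$. In an elementary extension, take $y$ with $I<y<[0,1]\setminus I$. We check that the cut of $y$ is not symmetric.

- If $I=I_\chi$ for some $\chi$, then $I$ has a supremum in $K$, so one side of the cut has an extreme point.
- Otherwise choose $x_\chi\in I\setminus I_\chi$ for each $\chi$. These points are cofinal in $I$, so $I$ has cofinality at most $\kappa$. If the cut were symmetric, saturation would give an element of $K$ between its two sides, which is absurd.

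Let $L$ be generated by $K$ and $y$. By Lemma 4.1 and Proposition 3.2,
$$g(y)=\varphi+\psi,$$
where $\varphi\in\langle K,y\rangle$ and either $\psi=0$ or $v(\psi)\notin vK+\mathbb Fv(t_0)$. But $\psi$ lies in the $\mathcal S$-definable closure of $K\cup\{t_0\}$. By Lemma 3.1(a), applied to $\mathcal S$, that field has value group $vK+\mathbb Fv(t_0)$. Hence $\psi=0$.

So $g$ agrees at $y$ with a function that is $\mathcal P$-definable over $K$. By o-minimality they agree on an interval $(x_1,x_2)$ with $x_1\in I$ and $x_2\in[0,1]\setminus I$. Then $g|_{[0,x_2]}$ is $\mathcal P$-definable over $K$, so $x_2\in I$. This contradiction proves Step 1.

**Step 2.** We show by induction on the number of variables that every $\mathcal S$-definable real function is $\mathcal P$-definable. Functions of no variables are constants. For the inductive step, a semialgebraic change of the last variable reduces us to $f:\mathbb R^n\times[0,1]\to\mathbb R$.

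By Step 1, each $f(a,\cdot)$ with $a\in K^n$ is $\mathcal P$-definable over $K$. By saturation, finitely many formulas suffice for all $a$. Combine them into one $\mathcal P$-formula $\chi(c,x,u)$. Then in $K$, and therefore in $\mathbb R$, for every $a$ there is a tuple $c$ such that $\chi(c,\cdot,\cdot)$ defines the graph of $f(a,\cdot)$.

By definable choice in $\mathcal S$, we can take $c=c(a)$ to be an $\mathcal S$-definable map on $\mathbb R^n$. By induction this map is $\mathcal P$-definable, and hence so is $f$. Applying this to characteristic functions gives $\mathcal S=\mathcal P$. ∎

## 5. Splitting off a holomorphic part

From now on $\mathcal P=\mathbb R_{\mathrm{an}}$ and $\mathbb F=\mathbb Q$. Fix a pair $(\mathbb R^*,\mathbb R)$ as in (T4), and let $(K,k)$ be any elementary extension of it. Let $O$ be the convex hull of $k$ in $K$, and let $\mathfrak m\ne0$ be its maximal ideal.

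In an elementary extension of $K$, take $z$ with
$$\mathfrak m<z<k^{>0}.$$
Let $L$ be the definable closure of $K\cup\{z\}$, and let $\mathcal O$ be the convex hull of $k$ in $L$. Then $z\in\mathfrak o$. Moreover,
$$\varepsilon z^{-N}\in\mathfrak o\qquad(\varepsilon\in\mathfrak m,\ N\in\mathbb N),\tag{5.1}$$
because $|\varepsilon|^{1/(N+1)}<z$. In particular $v(z)\notin vK$.

A $K$-definable function $\psi$ has **order** $\lambda\in k$ if $\psi(z)\asymp\beta z^\lambda$ for some $\beta\in K^\times$. By o-minimality, this means that there are positive $\beta\in K$, $\varepsilon\in\mathfrak m$ and $M,\theta\in k$ with
$$\beta t^\lambda\le|\psi(t)|\le M\beta t^\lambda\qquad(\varepsilon<t<\theta).$$
Thus, in a definable family, having order $\lambda$ is a first-order condition in the pair.

A function need not have an order; for example, the zero function has none. It has at most one, because for $0<\lambda\in k$ the element $z^\lambda$ has the same cut as $z$, so its value is not in $vK$.

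A **template** is a real power series $V(C_1,\dots,C_l,T)$ that converges near the closed unit polydisc. A **$V$-function** is a function
$$h(\zeta)=e\,V(c,\zeta/\rho),\qquad \zeta\in K[i],\ |\zeta|\le\rho,$$
where $e\in K$, $c\in[-1,1]^l\subset K^l$, and $\rho\in k$ with $0<\rho\le1$. It is essential that the radius $\rho$ lies in $k$.

**Proposition 5.1.** *For every $K$-definable $g:(0,1]\to K$ there are a template $V$ and a $V$-function $h$ such that $g-h$ has no order in $\mathbb N$.*

*Proof.* Put $\ell_0=1/z$ and $\ell_{j+1}=\log\ell_j$. Since $k$ is closed under $\exp$, every $\ell_j$ exceeds $k$. Consider a finite product $\prod\ell_j^{q_j}$ with rational exponents whose first nonzero exponent is positive. It exceeds $k$ and is at most $z^{-N}$ for some $N$. By (5.1), its value is not in $vK$.

So Proposition 3.2 applies to the sequence $z,\ell_1,\ell_2,\dots$. It gives
$$g(z)=\varphi+\psi,\qquad\varphi\in\langle K,z\rangle,\qquad\psi=0\ \text{ or }\ v(\psi)\notin vK+\mathbb Qv(z).\tag{5.2}$$

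*A Laurent expansion of $\varphi$.* Apply (T3) to $\varphi$. Since $v(z)\notin vK$, either $|z-\theta|=z(1-\theta/z)$ with $\theta/z\in\mathfrak o$, or $|z-\theta|=|\theta|(1-z/\theta)$ with $z/\theta\in\mathfrak o$. Substituting gives
$$\varphi=a_0z^{q}\,U_0(x_1,\dots,x_r),\qquad x_i=\beta_iz^{r_i}.$$
Here $a_0,\beta_i\in K$, the exponents are rational, the $x_i$ are finite, and $U_0$ is analytic near the real point infinitesimally close to $(x_1,\dots,x_r)$.

Let $d\geq 1$ be a common denominator of the exponents. If $r_i>0$, then $\beta_i\in O$ by (5.1). If $r_i<0$, then $\beta_i\in\mathfrak m$. We can therefore choose $\alpha\in k$ with $\alpha\ge1$, and then $0<\eta\in\mathfrak m$, such that
$$|\beta_i|\le\alpha^{dr_i}\quad(r_i>0),\qquad|\beta_i|\le(\eta/\alpha)^{d|r_i|}\quad(r_i<0).$$

Put $X=\alpha z^{1/d}$ and $Y=\eta/X$. Both lie in $\mathfrak o$. Each $x_i$ is a finite element of $K$ times a nonnegative integer power of $X$ or $Y$. Write each of these finite elements as a real number plus an infinitesimal. We obtain
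$$\varphi=aX^mU_1(c,X,Y),$$
where $a\in K$, $m\in\mathbb Z$, $c$ is a tuple of infinitesimals of $K$, and $U_1$ is a convergent series.

Regroup the monomials of $U_1$ using $XY=\eta$:
$$\varphi=aX^m\Big(\sum_{j\ge0}A_j(c,\eta)X^j+\sum_{j<0}A_j(c,\eta)Y^{-j}\Big).\tag{5.3}$$
The two sums are convergent series evaluated at $(c,\eta,X)$ and $(c,\eta,Y)$. The term of index $j$, including the factor $aX^m$, has the form $e_jz^{(m+j)/d}$ with $e_j\in K$.

*The holomorphic part.* Let $J=\{j:m+j\in d\mathbb N\}$. Only finitely many elements of $J$ are negative. So the terms of (5.3) with $j\in J$ add up to $aH(c,\eta,\alpha^dz)$ for a convergent series $H$. Multiplying all variables of $H$ by a small real $\tau\in(0,1]$ turns it into a template $V$. The sum then equals $h(z)$ for a $V$-function $h$ of radius $\rho=\tau\alpha^{-d}$.

*The remainder.* Apply (T5) to the two subseries of (5.3) with $j\notin J$. This gives
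$$\varphi-h(z)=\sum_{j\in J'}e_jz^{(m+j)/d}u_j,\qquad u_j\asymp1,$$
with $J'$ finite and disjoint from $J$. The nonzero terms have distinct values, all in $vK+(\mathbb Q\setminus\mathbb N)v(z)$. Together with (5.2), this shows that $g(z)-h(z)$ is zero or has value outside $vK+\mathbb Nv(z)$. ∎

## 6. A definable test for regularity

Let $\mathcal V$ be a finite nonempty set of templates. Let $\mathcal H(\mathcal V)$ consist of those functions
$$\zeta\mapsto eV(c,\theta\zeta)\qquad(V\in\mathcal V,\ e\in\mathbb R,\ c\in[-1,1]^l,\ 0<\theta\le1)$$
that are bounded by $1$ on the closed complex unit disc. This is a subanalytic family of holomorphic functions. It is closed under the substitutions $\zeta\mapsto\theta\zeta$ for $0<\theta\le1$.

Let $\mathbb S=(0,\infty)\cup\{\omega\}$, where $\omega$ is an isolated point, and put $r^\omega=0$. In first-order formulas we code $\omega$ by $-1$. For a definable $f:\mathbb R^n\to\mathbb R$, a point $p$ and $s\in\mathbb S$, consider the following condition.

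> **$(A_s)$** There is $\delta\in(0,1)$ such that, whenever $|\xi-p|<\delta$ and $0<|w|<\delta$, some $h\in\mathcal H(\mathcal V)$ satisfies
> $$|f(\xi+t\delta w)-f(\xi)-h(t)|\le|w|^s\qquad(-1\le t\le1).$$

For fixed $\mathcal V$, this is a definable condition on $p$, on $s$, and on any parameters of $f$.

### The test is sufficient

The first lemma is a classical argument of Bernstein–Zygmund type.

**Lemma 6.1.** *If $(A_s)$ holds at $p$ for a real $s$, then $s_f(p)\ge s$. If $(A_\omega)$ holds at $p$, then $f$ is analytic near $p$.*

*Proof.* Let $s$ be real. Fix a non-integer $\gamma\in(0,s)$ and an integer $m>s$. For $|\xi-p|<\delta$ and a unit vector $u$, put $G(t)=f(\xi+tu)-f(\xi)$. Let $r_j=2^{-j-1}\delta^2$. All constants below are independent of $\xi$, $u$ and $j$.

By $(A_s)$ there are holomorphic functions $h_j$ on $|t|\le r_j$, bounded by $1$, with $G-h_j=O(r_j^s)$ on $[-r_j,r_j]$. The harmonic measure of the diameter of a half-disc tends to $1$ at the centre. So the two-constants theorem gives $\tau\in(0,1/4)$ with
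$$h_{j+1}-h_j=O(r_j^\gamma)\quad\text{on the disc }|t|\le2\tau r_j.$$
By Cauchy's estimate, the $m$-th derivative of $h_{j+1}-h_j$ is $O(r_j^{\gamma-m})$ on $|t|\le\tau r_j$.

For small $t>0$, choose $J$ with $\tau r_{J+1}<mt\le\tau r_J$, and write
$$G=h_0+\sum_{j<J}(h_{j+1}-h_j)+(G-h_J).$$
Taking $m$-th forward differences gives
$$|\Delta^m_{tu}f(\xi)|\le Ct^m\Big(1+\sum_{j<J}r_j^{\gamma-m}\Big)+Cr_J^s=O(t^\gamma).\tag{6.1}$$

The function $f$ is Borel, and it is bounded near $p$ by $(A_s)$. Average $\Delta^m_{ry}f(\xi)$ against a smooth bump function of $y$ with integral $1$. By (6.1), this gives $\chi\in C_c^\infty(\mathbb R^n)$ such that $f-f*\chi_r=O(r^\gamma)$ uniformly near $p$, where $\chi_r=r^{-n}\chi(\cdot/r)$.

The smooth functions $f_r=f*\chi_r*\chi_r$ converge uniformly to $f$ near $p$, and
$$f_r-f_{2r}=(f*\chi_r-f*\chi_{2r})*(\chi_r+\chi_{2r}).$$
So the derivatives of order $j$ of $f_r-f_{2r}$ are $O(r^{\gamma-j})$. Summing over dyadic $r$ shows that $f$ is $C^\gamma$ near $p$. Thus $s_f(p)\ge s$.

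If $(A_\omega)$ holds at $p$, it also holds at all nearby points. By the first part, $f$ is $C^\infty$ near $p$. Cauchy's estimate gives $|\partial_u^jf(\xi)|\le j!\,r_0^{-j}$ for all $j\geq 1$, all unit vectors $u$ and all $\xi$ near $p$. By polarization, all partial derivatives of order $j$ are bounded by $C^jj!$ near $p$. So $f$ is analytic there. ∎

### The test is necessary for a suitable family

Call $(p,s)\in\mathbb R^n\times\mathbb S$ **regular** for $f$ if either $s$ is real and $s<s_f(p)$, or $s=\omega$ and $f$ is analytic near $p$. The regular pairs form an open set.

We now work in $(K,k)=(\mathbb R^*,\mathbb R)$. Let $\xi\in O^n$ have standard part $p$, let $w\in\mathfrak m^n\setminus\{0\}$, and put
$$g(t)=f(\xi+tw)-f(\xi).$$
A $V$-function $h$ of radius $\rho$ is **$s$-close** to $g$ if, for some real $\theta\in(0,\rho]$,
$$|h|\le1\ \text{ on the complex disc of radius }\theta,\qquad|g-h|\le|w|^s\ \text{ on }[-\theta,\theta].$$

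**Lemma 6.2.** *If $(p,s)$ is regular for $f$ and $g-h$ has no order in $\mathbb N$, then $h$ is $s$-close to $g$.*

*Proof.* If $s$ is real, choose a non-integer $\gamma$ with $s<\gamma<s_f(p)$. Taylor's formula, transferred to $\mathbb R^*$, gives $g=Q+R$ on $[-1,1]$. Here $Q$ is a polynomial with infinitesimal coefficients, and $|R|\le C|w|^\gamma$ for a real $C$.

If $s=\omega$, put $\gamma=\omega$, $R=0$ and $Q=g$. Extend $Q$ to complex arguments by the Taylor series of $f$ at $p$. In both cases $Q$ is infinitesimal on the complex unit disc.

Write $h=eV(c,t/\rho)$ and put $e'=\max(1,|e|)$. Decompose $c$, $e/e'$ and $1/e'$ into real and infinitesimal parts. This shows that $Q-h=e'H(c',t)$ on a disc of positive real radius, where $H$ is a convergent series and $c'$ is infinitesimal. By (T5), on a smaller such disc,
$$Q-h=\sum_{j\le N}e_jt^ju_j(c',t),\qquad e_j\in\mathbb R^*,\quad\tfrac12\le|u_j|\le2.$$

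Suppose the $e_j$ are not all zero, and let $m$ be the least index for which $v(e_m)$ is minimal. By (5.1), $(Q-h)(z)\asymp e_mz^m$. If $|w|^\gamma/e_m$ were infinitesimal, then (5.1) would give $R(z)/(e_mz^m)\in\mathfrak o$. Then $g-h$ would have order $m$, contrary to the hypothesis.

Hence every $|e_j|$ is at most a real multiple of $|w|^\gamma$. When $\gamma=\omega$, this says that all $e_j$ vanish. It follows that $h$ is infinitesimal on the disc. On its real diameter we get $|g-h|\le C'|w|^\gamma\le|w|^s$ for a real $C'$. ∎

Proposition 5.1 and Lemma 6.2 both involve the condition "no order in $\mathbb N$". This is an infinite conjunction, so compactness cannot be applied to it directly. The next proof shows that it suffices to exclude finitely many integers for each template.

**Theorem 6.3.** *Let $f:A\times\mathbb R^n\to\mathbb R$ be definable, with $A\neq\emptyset$ and $n\geq 1$. There are a finite set of templates $\mathcal V$ and a definable set $\Lambda\subset A\times\mathbb R$ with finite fibres such that:*

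1. *$\dim\{a:m\in\Lambda_a\}<\dim A$ for every $m\in\mathbb N$;*
2. *if $\Lambda_a\cap\mathbb N=\emptyset$ and $(p,s)$ is regular for $f_a$, then $f_a$ satisfies $(A_s)$ at $p$ with respect to $\mathcal V$.*

*Proof.* In any elementary extension $(K,k)$ of $(\mathbb R^*,\mathbb R)$, put
$$B=A(k)\times O^n\times(\mathfrak m^n\setminus\{0\}).$$
For $b=(a,\xi,w)\in B$, let $g_b(t)=f_a(\xi+tw)-f_a(\xi)$.

**Step 1: exceptional orders.** Fix a template $V$ and work in $(\mathbb R^*,\mathbb R)$. For $a\in A$, let $S_{V,a}$ be the set of $(p,s,\lambda)\in\mathbb R^n\times\mathbb S\times\mathbb R$ for which there are $b=(a,\xi,w)\in B$ and a $V$-function $h$ such that

- $\xi$ has standard part $p$;
- $g_b-h$ has order $\lambda$;
- $h$ is not $s$-close to $g_b$.

By (T4), the sets $S_{V,a}$ form a definable family.

Let $\Lambda_{V,a}$ be the set of $\lambda$ such that the last coordinate is constantly $\lambda$ on some nonempty relatively open subset of $S_{V,a}$. This set is definable, uniformly in $a$. It is countable because $S_{V,a}$ is second countable. By o-minimality it is finite.

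The total set $\Lambda_V\subset A\times\mathbb R$ therefore has dimension at most $\dim A$. By the fibre dimension formula, the set
$$N_V=\big\{m\in\mathbb N:\dim\{a:m\in\Lambda_{V,a}\}=\dim A\big\}$$
is finite.

**Step 2: compactness.** Let $Y_V$ be the set of $b\in B$ for which there is a $V$-function $h$ such that $g_b-h$ has no order in $N_V$. Since $N_V$ is finite, $Y_V$ is defined by a first-order formula in the pair.

By Proposition 5.1, the sets $Y_V$ cover $B$ in every elementary extension $(K,k)$. By compactness, finitely many of them cover $B$. Let $\mathcal V$ be the corresponding set of templates, and put
$$\Lambda=\bigcup_{V\in\mathcal V}\big(\Lambda_V\setminus(A\times N_V)\big).$$
Assertion 1 holds by the definition of $N_V$.

**Step 3: the remaining integer orders.** Suppose that $\Lambda_a\cap\mathbb N=\emptyset$ and that $(p,s)$ is regular for $f_a$, but that $(A_s)$ fails at $p$. Transfer this failure to $\mathbb R^*$ and take $\delta$ infinitesimal. We obtain $b=(a,\xi,w)\in B$, with $\xi$ of standard part $p$, such that no member of $\mathcal H(\mathcal V)$, interpreted in $\mathbb R^*$, approximates $t\mapsto g_b(\delta t)$ within $|w|^s$ on $[-1,1]$.

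By Step 2, there are $V\in\mathcal V$ and a $V$-function $h$ such that $g_b-h$ has no order in $N_V$. The function $h$ is not $s$-close to $g_b$, since otherwise $t\mapsto h(\delta t)$ would be such an approximation. By Lemma 6.2, $g_b-h$ has an order $m\in\mathbb N$. Thus
$$(p,s,m)\in S_{V,a},\qquad m\notin N_V.$$

Since $m\notin\Lambda_a$, it follows that $m\notin\Lambda_{V,a}$. So $S_{V,a}$ contains points $(p',s',\lambda')$ arbitrarily close to $(p,s,m)$ with $\lambda'\ne m$. For a sufficiently close such point, $(p',s')$ is regular and $\lambda'\notin\mathbb N$.

Let $b'$ and $h'$ witness that this point lies in $S_{V,a}$. Orders are unique, so $g_{b'}-h'$ has no order in $\mathbb N$. Yet $h'$ is not $s'$-close to $g_{b'}$. This contradicts Lemma 6.2. ∎

## 7. Proofs of Theorems A, B and C

We extend all functions by zero outside their domains.

*Proof of Theorem B.* Take $\mathcal V$ and $\Lambda$ from Theorem 6.3, and put
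$$\sigma(a,p)=\sup\big(\{0\}\cup\{s\in(0,\infty):f_a\text{ satisfies }(A_s)\text{ at }p\}\big),$$
$$W=\{(a,p):f_a\text{ satisfies }(A_\omega)\text{ at }p\}.$$
Both are definable. By Lemma 6.1, $\sigma(a,\cdot)\le s_{f_a}$, and $W_a$ is contained in the analytic locus of $f_a$. By Theorem 6.3, equality holds in both when $\Lambda_a\cap\mathbb N=\emptyset$. ∎

*Proof of Theorem A.* Apply Theorem B with $A$ a single point. Its first assertion then says that $\Lambda_a\cap\mathbb N=\emptyset$. So $s_f$ and the analytic locus are definable. The $C^\infty$ locus is the interior of $\{s_f=\infty\}$.

For the last assertion we use a theorem of Poly and Raby [PR]. A closed set is a $C^\infty$ (respectively analytic) submanifold near one of its points if and only if its squared distance function is $C^\infty$ (respectively analytic) near that point. Apply this to $\overline X$, at those points of $X$ near which $X$ and $\overline X$ coincide. ∎

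For Theorem C we first remove the exceptional parameters.

**Lemma 7.1.** *Let $f:A\times\mathbb R^n\to\mathbb R$ and $X\subset A\times\mathbb R^n$ be definable. Suppose that $f_a$ is analytic near $p$ for every $(a,p)\in X$. Then there is a single finite $\mathcal V$ for which $f_a$ satisfies $(A_\omega)$ at $p$ for every $(a,p)\in X$.*

*Proof.* Take $\mathcal V$ and $\Lambda$ from Theorem 6.3. Let $A'$ be the set of $a$ for which $(A_\omega)$ fails at some point of $X_a$. This set is definable, and it is contained in $\bigcup_{m\in\mathbb N}\{a:m\in\Lambda_a\}$.

By the Baire category theorem, a cell is not a countable union of definable sets of smaller dimension. So $\dim A'<\dim A$. By induction on dimension, finitely many further templates suffice over $A'$. Add them to $\mathcal V$. ∎

*Proof of Theorem C(1).* Apply Lemma 7.1 with $X=U$. Suppose that some $h\in\mathcal H(\mathcal V)$ satisfies
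$$h(t)=f_a(\xi+tw)-f_a(\xi)\qquad(-1\le t\le1).$$
Then $h$ is unique by the identity theorem, and we put
$$F_a(\xi+iw)=f_a(\xi)+h(i).$$
This defines a definable partial function $F$. By $(A_\omega)$, the domain of $F_a$ contains a complex neighbourhood of each $p\in U_a$; for $w=0$ take $h=0$.

Let $\tilde f$ be a holomorphic extension of $f_a$ to a complex ball about $p$. For $\xi+iw$ close to $p$, the identity theorem gives $h(\zeta)=\tilde f(\xi+\zeta w)-f_a(\xi)$. Hence $F_a=\tilde f$ near $p$.

Let $\Omega_a$ be the set of points near which $F_a$ is defined and holomorphic. By the Cauchy–Riemann equations, these open sets form a definable family. We have just shown that $U_a\subset\Omega_a$ and that $F_a$ extends $f_a$. ∎

*Proof of Theorem C(2).* We first show that, for any finite $\mathcal V$, there is an $N$ such that members of $\mathcal H(\mathcal V)$ are determined by their $N$-jets at $0$. After division by a constant, the difference of two members has the form
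$$eV(c,\theta\zeta)-e'V'(c',\theta'\zeta),$$
with all parameters in a compact box. By (T5), near each point of that box, the vanishing of a fixed finite number of Taylor coefficients in $\zeta$ forces the difference to vanish identically. Compactness gives $N$.

Consequently there is a subanalytic function $\Phi$ such that
$$h(t)=\Phi\big(h'(0),\dots,h^{(N)}(0),t\big)\qquad(-1\le t\le1)$$
for every $h\in\mathcal H(\mathcal V)$ with $h(0)=0$.

By treating $(a,p)$ as the parameter, it suffices to prove the following statement. If $(f_a)$ is a definable family of functions that are analytic near $0\in\mathbb R^n$, then $f_a=G(c(a),\cdot)$ near $0$, with $G$ subanalytic and $c$ definable. We use induction on $n$. The case $n=0$ is trivial.

Write $y=(y',y_n)$. By Lemma 7.1 and definable choice, there are a finite $\mathcal V$ and a definable $r=r(a)>0$ such that
$$t\mapsto f_a(y',rt)-f_a(y',0)$$
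belongs to $\mathcal H(\mathcal V)$ for all $y'$ near $0$. Hence, near $0$,
$$f_a(y)=f_a(y',0)+\Phi\big(r\,\partial_nf_a(y',0),\dots,r^N\partial_n^Nf_a(y',0),\,y_n/r\big).$$
The functions $\partial_n^jf_a(\cdot,0)$, for $0\le j\le N$, form definable families that are analytic near $0\in\mathbb R^{n-1}$. Apply the induction hypothesis to each of them, and include $r(a)$ among the coordinates of $c(a)$. ∎

**Remark.** For a function definable in $\mathbb R_{\exp}$, Theorem A gives definability of the loci in $\mathbb R_{\mathrm{an,exp}}$. We do not know whether they are always definable in $\mathbb R_{\exp}$ itself.
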